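\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\rank}{rank}

\title[Hurwitz zeta values are independent in bounded degree]{Almost all Hurwitz zeta values are algebraically independent in bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Consider the Hurwitz zeta values $\zeta(k,x)$ of bounded weight $k\geq 2$ at the rationals $0<x<\frac12$ of denominator at most $Q$. We show that, once the denominators avoid a set of $(\log Q)^{O(1)}$ primes, no bounded number of these values satisfies a polynomial relation of bounded degree. The size of the coefficients is not restricted, and they may involve fixed constants such as $\pi$ and odd zeta values. The same holds for the odd parts of the Hurwitz zeta values and for their $p$-adic analogues. In particular, for every $D$ all but $(\log D)^{O(1)}$ of the numbers $\zeta(k,j/D)$ are irrational. The proof is elementary.
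\end{abstract}

\maketitle

The numbers
\[
	\pi,\ \zeta(3),\ \zeta(5),\ \zeta(7),\ \dots
\]
are expected to be algebraically independent. The established results towards this conjecture concern linear relations. Ap\'ery proved that $\zeta(3)$ is irrational \cite{apery}, and Fauzan has recently given a proof for $\zeta(5)$ \cite{fauzan}. Ball and Rivoal showed that the odd zeta values span a space of infinite dimension \cite{ball_rivoal}. For large $s$, those up to $\zeta(s)$ span a space of dimension at least $0.21\sqrt{s/\log s}$ by a theorem of Fischler \cite{fischler}, and at least $2.78\sqrt{s\log\log s/\log s}$ of them are irrational by a theorem of Fischler, Lai, Sprang and Zudilin \cite{flsz}.

The last result goes back to the `twists' of Zudilin \cite{zudilin} and Sprang \cite{sprang}. These place $\zeta(k)$ inside the larger family of the values at rational points of the \emph{Hurwitz zeta function}
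\[
	\zeta(k,x)=\sum_{m=0}^\infty\frac{1}{(x+m)^k}.
\]
For $x\in\QQ\setminus\ZZ$, the sum $\zeta(k,x)+(-1)^k\zeta(k,1-x)$ is an algebraic multiple of $\pi^k$. The role of the odd zeta values is therefore played by the \emph{odd parts}
\[
	\zeta^-(k,x)=\zeta(k,x)-(-1)^k\zeta(k,1-x).
\]
For $0<x<1$, all algebraic relations between them should follow from the symmetry $x\mapsto 1-x$ and from the distribution relations
\begin{equation}\label{eq_distribution}
	\sum_{j=0}^{D-1}\zeta\Big(k,x+\frac jD\Big)=D^k\zeta(k,Dx).
\end{equation}
The linear case, for one weight $k$ and one denominator $D$, is part of the Chowla--Milnor conjecture \cite{milnor}. Improving on work with Lai \cite{lai_li}, Li \cite{li} has shown that for fixed $k$ the numbers $\zeta^-(k,j/D)$ span a space of dimension $\gg\sqrt{D/\log D}$, and that
\[
	\gg\frac{\varphi(D)\log\log D}{\log D}
\]
of them are irrational. The known linear independence theorems for $p$-adic Hurwitz zeta values, such as those of Bel \cite{bel} and Kawashima--Po\"els \cite{kawashima_poels}, concern points with $|x|_p>1$.

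This note treats \emph{polynomial} relations. Fix $r$, $s$ and $\Delta$. We construct, for every $Q$, a set of $O((\log Q)^C)$ primes with the following property. If $x_1,\dots,x_r\in(0,\frac12)$ are distinct rationals whose denominators are at most $Q$ and avoid these primes, then the numbers
\[
	\zeta^-(k,x_i),\qquad 2\leq k\leq s,\quad 1\leq i\leq r,
\]
satisfy no polynomial equation of degree at most $\Delta$ (Theorem \ref{thm_main}). The coefficients may lie in any fixed finite-dimensional $\QQ$-vector space of complex numbers. Some primes must be excluded because of \eqref{eq_distribution}. Already the simplest case of the method replaces Li's count by $\varphi(D)-O((\log D)^C)$ irrational values among the $\varphi(D)$ reduced fractions (Corollary \ref{cor_single}). Everything is proved at the same time for $\zeta(k,x)$ and for the $p$-adic Hurwitz zeta function on $\ZZ_p$.

The idea is as follows. The finite sums $\zeta(k,x)-\zeta(k,x+j)$ are rational. We form a large matrix from monomials in these sums, with one block of rows for each point that carries a relation. Each entry is a combination of products of two factors. One is a monomial in the unknown values $\zeta(k,x)$. The other is analytic in $x+j$, hence close to a polynomial. The relations confine the first factors to a small space, so the matrix is very close to one of small rank. By integrality, it has small rank itself. A zero estimate then forces the points onto a few rational hyperplanes, and we conclude by induction on the dimension. The relation may change from point to point. To allow for this, its coefficients are treated as additional variables.

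The scheme is that of Schneider's method \cite{schneider}, in the determinant form of Laurent \cite{laurent} and Bombieri--Pila \cite{bombieri_pila}. Multiplying a relation by all monomials of high degree is Siegel's device \cite{siegel}. The zero estimate combines a difference analogue of the Wronskian argument with the descent of Masser \cite{masser}. Beyond basic analysis, only Chebyshev's bound $d_n:=\lcm\{1,\dots,n\}\leq 4^n$ and B\'ezout's inequality are needed.

The result has clear limits. It does not decide the irrationality of any individual number, it does not improve the count of irrational odd zeta values, and it does not give transcendence, since the exceptional set depends on $\Delta$. We also point out that a proof of the algebraic independence of all non-critical complex Dirichlet $L$-values has recently been announced. It is quoted as an external input in \cite[Input 4.4]{joint} and \cite[Appendix A]{li}. We have not verified it and do not use it. If correct, it goes beyond our results on complex values with rational coefficients. The quoted statement does not cover the $p$-adic case.

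\section{Integrality results}

Fix a place $v$ of $\QQ$ and let $\CC_v$ be $\CC$ or $\CC_p$. For $k\geq2$ we define a function $Z_k$, together with a step $b$ and a function $\chi$.

If $v=\infty$, let $Z_k(x)$ be either $\zeta(k,x)$ or $\frac12\zeta^-(k,x)$, and put $b=1$, $\chi=1$. In both cases
\begin{equation}\label{eq_series}
	Z_k(x)=\sum_{m\in\ZZ}\frac{\epsilon_m}{(x+m)^k}\qquad\text{with }|\epsilon_m|\leq1.
\end{equation}
If $v=p$, let $\Gamma_p$ be Morita's gamma function \cite{morita} and let
\[
	Z_k(x)=\frac{(-1)^k}{(k-1)!}\,\frac{d^k}{dx^k}\log_p\Gamma_p(x),\qquad x\in\ZZ_p,
\]
be the $p$-adic Hurwitz zeta function on $\ZZ_p$. Put $b=p^2$, and let $\chi$ be the characteristic function of $\ZZ_p^\times$. In this case all rational arguments are understood to be $p$-integral. For every $v$ we have
\begin{equation}\label{eq_difference}
	Z_k(x)-Z_k(x+1)=\frac{\chi(x)}{x^k},
\end{equation}
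where the right-hand side is $0$ if $\chi(x)=0$. For $v=p$ we use nothing about $Z_k$ except \eqref{eq_difference} and its continuity.

We start with two familiar facts on denominators.

\begin{lem}\label{lem_binom}
Let $q\geq1$ and $a\geq0$ be integers and $x\in\frac1q\ZZ$. Then $q^{2a}\binom xa\in\ZZ$.
\end{lem}
\begin{proof}
At a prime $\ell\nmid q$, the polynomial $\binom{X}{a}$ maps $\ZZ_\ell$ to itself. At a prime $\ell\mid q$, use $q^aa!\binom xa\in\ZZ$ and the fact that $\ell^{a+1}\nmid a!$.
\end{proof}

\begin{lem}\label{lem_lcm}
Let $q,A\geq1$ be integers and $x\in\frac1q\ZZ\setminus\ZZ$ with $|x|\leq A$. There is a positive integer $E\leq(4q)^{5A}$ such that $E/(x+m)\in\ZZ$ for all integers $m$ with $|m|\leq A$.
\end{lem}
\begin{proof}
Put
\begin{equation}\label{eq_phi}
	\phi_A(z):=\frac{1}{(2A)!}\prod_{|m|\leq A}(z+m).
\end{equation}
For $|m|\leq A$ we have
\[
	\frac{\phi_A(x)}{x+m}=\binom{x+m-1}{A+m}\binom{x+A}{A-m}\binom{2A}{A+m}^{-1}.
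\]
The last binomial coefficient divides $d_{2A}$. By Lemma \ref{lem_binom}, the number $d_{2A}q^{4A}\phi_A(x)/(x+m)$ is an integer. So we may take $E=d_{2A}q^{4A+1}|\phi_A(x)|$. The bound follows from $|\phi_A(x)|\leq(2A)^{2A+1}/(2A)!\leq e^{3A}$.
\end{proof}

Fix integers $r\geq1$ and $s\geq2$, and put $\sigma=r(s-1)$. The constants $c_1,c_2,\ldots\geq 1$ depend only on $v,r,s$. Let $1\leq g\leq r$, and let $H\geq1$ and $Q\geq3$ be integers. A \emph{system of height at most $H$} consists of non-zero linear forms $L_1,\dots,L_r$ in $Y=(Y_1,\dots,Y_g)$ with integer coefficients, such that $L_i\neq\pm L_{i'}$ for $i\neq i'$ and the absolute values of the coefficients of each $L_i$ have sum at most $H$. For such a system we write
\[
	Z(Y):=\big(Z_k(L_i(Y))\big)_{2\leq k\leq s,\ 1\leq i\leq r}.
\]
The \emph{denominator} of $y\in\QQ^g$ is the least common denominator of its coordinates. We call $y\in\QQ^g\cap[0,1)^g$ \emph{admissible} if its denominator is at most $Q$ and no $L_i(y)$ is an integer.

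Until the end of Section \ref{sec_nonvanishing} we fix a system and a non-empty set $I$ of admissible points. If $v=p$, we assume that all points of $I$ are congruent modulo $b\ZZ_p^g$. Choose $y_0\in I$ and put $\chi_i(m)=\chi(L_i(y_0)+m)$. For $j\in\ZZ^g$ define a vector $R_j\in\QQ(Y)^\sigma$ by
\begin{equation}\label{eq_R}
	R_{j,k,i}(Y):=\sum_{m=0}^{bL_i(j)-1}\frac{\chi_i(m)}{(L_i(Y)+m)^k}.
\end{equation}
Here $\sum_{m=0}^{a-1}$ means $-\sum_{m=a}^{-1}$ if $a<0$. As $\chi_i$ has period $b$, we have
\begin{equation}\label{eq_cocycle}
	R_{j+j'}(Y)=R_j(Y)+R_{j'}(Y+bj),
\end{equation}
and \eqref{eq_difference} gives
\begin{equation}\label{eq_RZ}
	R_j(y)=Z(y)-Z(y+bj)\qquad\text{for }y\in I.
\end{equation}

We also fix an integer $N\geq1$ and a non-zero $\QQ$-vector space $U$ of functions $I\to\QQ$, with a basis of integer-valued functions. Let $X=(X_{k,i})$ be $\sigma$ variables and put
\[
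	\rho:=\dim U\cdot\binom{N+\sigma}{\sigma}=\dim\big(U\otimes\QQ[X]_{\leq N}\big),
\]
where the subscript bounds the total degree. The parameter $n$ tends to infinity, and \emph{large} means large in terms of all the data fixed so far. Put
\[
	K:=NHn.
\]
The matrix $\cM_n$ has rows $(y,j)\in I\times\{0,\dots,n\}^g$. Its $\rho K^g$ columns are the triples $(u,\mu,\alpha)$, where $u$ is in the basis of $U$, $\mu\in\ZZ_{\geq0}^\sigma$ has $|\mu|\leq N$, and $\alpha\in\{0,\dots,K-1\}^g$. The entries are
\[
	u(y)\,R_j(y)^\mu\binom{y+bj}{\alpha},\qquad\text{where }\binom{Y}{\alpha}:=\prod_{t=1}^g\binom{Y_t}{\alpha_t}.
\]

\begin{lem}\label{lem_integral}
Let $n$ be large. There are positive integers $D_y\leq Q^{c_1K}$ such that multiplying each row $(y,j)$ by $D_y$ turns $\cM_n$ into an integer matrix with entries of absolute value at most $Q^{c_1K}$.
\end{lem}
\begin{proof}
Let $q$ be the denominator of $y$. Let $E_i$ be the integer of Lemma \ref{lem_lcm} for $x=L_i(y)$ and $A=bHn$. Then $E_i^sR_{j,k,i}(y)\in\ZZ$. By Lemma \ref{lem_binom}, the integer
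\[
	D_y:=q^{2gK}\prod_{i=1}^rE_i^{sN}\leq Q^{2gK}(4Q)^{5brsK}
\]
clears all denominators in the row. For the size of the entries, use $|R_{j,k,i}(y)|\leq bHnQ^s$ and $|\binom xa|\leq2^{|x|+a+1}$, and recall that $u(y)$ does not depend on $n$.
\end{proof}

\section{Asymptotic behaviour}

The second term in \eqref{eq_RZ} is the value of an analytic function which does not depend on the point $y\in I$. We approximate its monomials by polynomials.

\begin{lem}\label{lem_approx}
Let $n$ be large and let $T\geq1$ be any integer. There are numbers $\Phi_{y,j}\in\CC_v^\times$ and, for $|\nu|\leq N$, polynomials $F_\nu\in\CC_v[Y]$ of degree less than $T$ in each variable, such that
\[
	\Big|Z(y+bj)^\nu-\frac{F_\nu(y+bj)}{\Phi_{y,j}}\Big|_v\leq Q^{c_2K}2^{-T}
\]
for all rows $(y,j)$.
\end{lem}
\begin{proof}
Let $v=\infty$ and put $A=4Hn+1$. For $|z|\leq A-1$ and $|m|\leq A$, the polynomials $\phi_A(z)$ and $\phi_A(z)/(z+m)$ from \eqref{eq_phi} are bounded by $e^{3A}$. The terms with $|m|>A$ contribute at most $2$ to \eqref{eq_series}. Hence $\phi_A^sZ_k$ is holomorphic and bounded by $(2A+3)e^{3sA}$ on this disc. Put
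\[
	\Phi(Y):=\prod_{i=1}^r\phi_A(L_i(Y))^{sN}.
\]
Then $\Phi Z^\nu$ is holomorphic and bounded by $e^{O(K)}$ on the polydisc $|Y_t|\leq4n$, with an implied constant depending only on $r$ and $s$. Let $F_\nu$ be the part of its Taylor series at $0$ that has degree less than $T$ in each variable. The points $y+j$ lie in the polydisc of radius $2n$. There, Cauchy's estimates give $|\Phi Z^\nu-F_\nu|\leq e^{O(K)}2^{-T}$.

It remains to bound $\Phi_{y,j}:=\Phi(y+j)$ from below. Let $z=L_i(y+j)$. The two factors $z+m$ of absolute value less than $1$ have absolute value at least $1/Q$. The product of the others is at least $a!\,a'!$ in absolute value, for some $a+a'=2A-1$. Thus $|\phi_A(z)|\geq Q^{-2}4^{-A}/A$, and $|\Phi_{y,j}|\geq Q^{-O(K)}$.

Now let $v=p$. For $x\in\ZZ_p$ and an integer $t\geq0$, equation \eqref{eq_difference} and the binomial series give
\[
	Z_k(x)-Z_k(x+bt)=\sum_{a\geq0}\binom{-k}{a}\Big(\sum_{m=0}^{b-1}\frac{\chi(x+m)}{(x+m)^{k+a}}\Big)\,b^a\,\frac{B_{a+1}(t)-B_{a+1}(0)}{a+1},
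\]
with the Bernoulli polynomials $B_a(t)$. Their coefficients have $p$-adic absolute value at most $p$, and $|a+1|_p^{-1}\leq p^a$. So the $a$-th term is a polynomial in $t$ of degree at most $a+1$ with coefficients bounded by $p^{1-a}$. By continuity the identity holds for all $t\in\ZZ_p$. It follows that $Z(y_0+bt)^\nu$ is given on $\ZZ_p^g$ by a power series whose coefficient of $t^\gamma$ is $O(p^{-|\gamma|})$, with a constant independent of $n$. Every point $y+bj$ has the form $y_0+bt$ with $t\in\ZZ_p^g$. We truncate this series and take $\Phi_{y,j}=1$.
\end{proof}

Let $\rho'$ be the dimension of the $\CC_v$-vector space spanned by the functions
\begin{equation}\label{eq_functions}
	I\to\CC_v,\quad y\mapsto u(y)Z(y)^\nu\qquad(u\in U,\ |\nu|\leq N).
\end{equation}
Relations between zeta values will enter the proof only through this number.

\begin{lem}\label{lem_rank}
There is a constant $c_3$ such that, with $J:=\lceil c_3\log Q\rceil$ and for all large $n$,
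\[
	\rank\cM_n\leq2\rho'(2J)^gK^g.
\]
\end{lem}
\begin{proof}
Put $T=JK$ and let $\cM$ be the integer matrix of Lemma \ref{lem_integral}. By \eqref{eq_RZ}, its entries are
\[
	D_y\sum_{\nu\leq\mu}(-1)^{|\nu|}\binom\mu\nu\,u(y)Z(y)^{\mu-\nu}\cdot Z(y+bj)^{\nu}\binom{y+bj}{\alpha}.
\]
Replace $Z(y+bj)^\nu$ by $F_\nu(y+bj)/\Phi_{y,j}$, and call the new matrix $\cM'$. Up to the row factors $D_y/\Phi_{y,j}$, each column of $\cM'$ is a linear combination of products of a function \eqref{eq_functions} and a monomial in $y+bj$ of degree less than $K+T\leq 2T$ in each variable. Therefore
\[
	\rank\cM'\leq\rho'(2T)^g.
\]
By Lemmas \ref{lem_integral} and \ref{lem_approx} there is $c_4\geq c_1$ such that, for large $n$, the entries of $\cM-\cM'$ have $v$-adic absolute value at most $Q^{c_4K}2^{-T}$. Those of $\cM'$ are then bounded by $2Q^{c_4K}$.

Suppose that $\cM$ has a non-zero minor $\Theta$ of order $h>2\rho'(2T)^g$. Split each column according to $\cM=\cM'+(\cM-\cM')$ and expand. A term vanishes unless at least $h/2$ of its columns come from $\cM-\cM'$. Thus
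\[
	|\Theta|_v\leq2^hh!\,(2Q^{c_4K})^h\,2^{-Th/2}.
\]
On the other hand, $\Theta$ is a non-zero integer, so that
\[
	|\Theta|_v\geq|\Theta|^{-1}\geq(h!\,Q^{c_4Kh})^{-1}.
\]
Since $h\leq\rho K^g$, we obtain $2^{JK/2}\leq4\rho^2K^{2g}Q^{2c_4K}$. With $c_3=6c_4$ this is false for large $n$.
\end{proof}

\section{Non-vanishing results}\label{sec_nonvanishing}

We now show that the columns of $\cM_n$ are independent unless some points of $I$ are in special position. The first two lemmas express the algebraic independence of the sums \eqref{eq_R}. They are an instance of the usual telescoping criterion of difference algebra, compare \cite{hardouin_singer}.

\begin{lem}\label{lem_telescope}
Let $0\neq\gamma\in\QQ^\sigma$. There is a standard basis vector $j\in\ZZ^g$ such that $\sum_{k,i}\gamma_{k,i}R_{j,k,i}(Y)$ is not of the form $f(Y)-f(Y+bj)$ with $f\in\QQ(Y)$.
\end{lem}
\begin{proof}
Among the pairs $(k,i)$ with $\gamma_{k,i}\neq0$, choose one for which the greatest common divisor $\lambda$ of the coefficients of $L_i$ is maximal. Write $L_i=\lambda L$, and choose $j$ with $a:=L(j)\neq0$.

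The sum $R_{j,k,i}$ runs over $b\lambda|a|$ consecutive integers. One of them, say $m_0$, satisfies $m_0\equiv1\pmod\lambda$ and $\chi_i(m_0)=1$. Indeed, if $v=\infty$, or if $v=p$ divides $\lambda$, the second condition follows from the first. Otherwise, use the Chinese remainder theorem.

Choose $y^*\in\CC^g$ with algebraically independent coordinates and restrict all functions to the line $Y=y^*+tj$. Put $t_0=-(L_i(y^*)+m_0)/(\lambda a)$. For $f\in\CC(t)$, let $S(f)$ be the sum over $t_1\in t_0+b\ZZ$ of the coefficients of $(t-t_1)^{-k}$ in the partial-fraction decomposition of $f$. Then $S$ vanishes on all differences $f(t)-f(t+b)$.

Suppose that a term $(L_{i'}(Y)+m)^{-k'}$ with $\gamma_{k',i'}\neq0$ contributes to $S$. Then $k'=k$ and
\[
	\frac{L_{i'}(y^*)+m}{L_{i'}(j)}\equiv\frac{L_i(y^*)+m_0}{\lambda a}\pmod b.
\]
By the choice of $y^*$, we get $L_{i'}=\lambda'L$ with $\lambda'\in\ZZ$, and $m/\lambda'-m_0/\lambda\in ab\ZZ$. As $m_0$ is prime to $\lambda$, it follows that $\lambda\mid\lambda'$. By maximality $\lambda'=\pm\lambda$, hence $i'=i$. Finally, $m\equiv m_0\pmod{ab\lambda}$ forces $m=m_0$. So $S$ takes the value $\pm\gamma_{k,i}(\lambda a)^{-k}\neq0$ on our sum.
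\end{proof}

By \eqref{eq_cocycle}, the formula
\[
	(\tau^jG)(Y,X):=G\big(Y+bj,\,X+R_j(Y)\big)
\]
defines an action of $\ZZ^g$ on $\QQ(Y)[X]$. We extend it to $U\otimes\QQ(Y)[X]$, with the trivial action on $U$.

\begin{lem}\label{lem_constant}
Let $\cN\neq0$ be a $\QQ(Y)$-subspace of $U\otimes\QQ(Y)[X]$ which is stable under $\tau^j$ for all standard basis vectors $j$. Then $\cN$ contains a non-zero element of $U$.
\end{lem}
\begin{proof}
Choose $0\neq G\in\cN$ of minimal degree $\delta$ in $X$. Subject to this, let it have as few terms $u\otimes X^\mu$ of degree $\delta$ as possible. We may assume that one of these terms has coefficient $1$. Then $\tau^jG-G$ has fewer terms of degree $\delta$, so it is zero. In particular, the coefficients of the homogeneous part $G_\delta$ are invariant under $b\ZZ^g$. Hence they are rational numbers.

If $\delta\geq1$, the terms of degree $\delta-1$ give
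\[
	G_{\delta-1}(Y,X)-G_{\delta-1}(Y+bj,X)=\sum_{k,i}R_{j,k,i}(Y)\frac{\partial G_\delta}{\partial X_{k,i}}
\]
for every standard basis vector $j$. Take the coefficient of some $u\otimes X^\mu$ that occurs in one of the derivatives. This contradicts Lemma \ref{lem_telescope}. So $\delta=0$ and $G\in U$.
\end{proof}

\begin{lem}\label{lem_minor}
Let $n$ be large and suppose that $\rank\cM_n<\rho K^g$. Then there are $0\neq u\in U$ and $0\neq F\in\QQ[Y]$ with $\deg F\leq2g\rho K$, such that
\[
	u(y)F(y+bj)=0\qquad\text{for all }y\in I,\ j\in\{0,\dots,n-\rho\}^g.
\]
\end{lem}
\begin{proof}
We evaluate elements of $U\otimes\QQ[Y,X]$ at a row $(y,j)$ by substituting $u(y)$ for $u$, $y+bj$ for $Y$, and $R_j(y)$ for $X$. A relation between the columns is a non-zero $G$, of degree at most $N$ in $X$ and at most $gK$ in $Y$, which vanishes at all rows.

Consider the $\QQ(Y)$-span of the $\tau^{j'}G$ with $j'\in\ZZ_{\geq0}^g$ and $|j'|\leq t$. These spans increase with $t$ and have dimension at most $\rho$. So two consecutive ones agree for some $t<\rho$, and this span $\cN$ satisfies the hypothesis of Lemma \ref{lem_constant}. Let $0\neq u\in\cN\cap U$.

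Choose a basis of $\cN$ among the $\tau^{j'}G$ with $|j'|<\rho$. Their denominators are cleared by a product of factors $L_i(Y)+m$ which does not depend on $n$. We obtain a basis $G_1,\dots,G_h$ with $h\leq\rho$ whose coordinates are polynomials in $Y$, of degree at most $2gK$ for large $n$. Let $F$ be a non-zero minor of order $h$ of the matrix of these coordinates. By Cramer's rule,
\[
	F\cdot u=f_1G_1+\dots+f_hG_h\qquad\text{with }f_1,\dots,f_h\in\QQ[Y].
\]
No factor $L_i(Y)+m$ vanishes at a row. By \eqref{eq_cocycle}, the value of $\tau^{j'}G$ at $(y,j)$ is the value of $G$ at $(y,j+j')$. So the right-hand side vanishes at $(y,j)$ whenever $j\in\{0,\dots,n-\rho\}^g$.
\end{proof}

A \emph{periodic hyperplane} is a set
\[
	\{y\in\QQ^g:\langle a,y\rangle\equiv\theta\pmod 1\}\qquad\text{with }0\neq a\in\ZZ^g,\ \theta\in\QQ.
\]
Its \emph{height} is $|a|:=\max_t|a_t|$. We use B\'ezout's inequality in the following form. The common zero set in $\CC^g$ of any family of polynomials of degree at most $D$ has at most $D^{g-\delta}$ irreducible components of dimension $\delta$. Indeed, these are components of the zero set of $g-\delta$ general linear combinations of the polynomials, to which \cite[Example 12.3.1]{fulton} applies. The proof of the next lemma follows the pattern of \cite{masser}.

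\begin{lem}\label{lem_hyperplanes}
Let $A\geq1$ and $n>A^g$ be integers, and let $S\subset\QQ^g$. Suppose that a non-zero polynomial $F$ of degree at most $An$ vanishes on $S+\{0,\dots,gn\}^g$. Then $S$ is covered by at most $g^2A^g$ periodic hyperplanes of height at most $g!A^{g^2}$.
\end{lem}
\begin{proof}
For $0\leq t\leq g$, let $V_t\subset\CC^g$ be the common zero set of the polynomials $F(Y+j)$ with $j\in\{0,\dots,tn\}^g$. Fix $z\in S$, and let $\delta_t$ be the largest dimension of a component of $V_t$ that meets $z+\ZZ^g$. Since $z\in V_g$, we have
\[
	g-1\geq\delta_0\geq\delta_1\geq\dots\geq\delta_g\geq0.
\]
Thus $\delta_t=\delta_{t+1}=:\delta$ for some $t<g$. Let $V$ be a component of $V_{t+1}$ of dimension $\delta$ that meets $z+\ZZ^g$. For $j\in\{0,\dots,n\}^g$, the translate $V+j$ lies in $V_t$ and meets $z+\ZZ^g$. So it is a component of $V_t$, and there are at most $(An)^{g-\delta}$ distinct such translates.

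Let $\Gamma=\{j\in\ZZ^g:V+j=V\}$, of rank $\gamma$. By Zariski density, $V$ is stable under the complex span $\Gamma_\CC$, so $\gamma\leq\delta$. Number the coordinates so that the images of the first $g-\gamma$ standard basis vectors in $\RR^g/\Gamma_\RR$ span a parallelepiped of maximal volume. Translation in these directions alone gives $(n+1)^{g-\gamma}$ distinct translates. As $n>A^g$, this forces $\gamma=\delta$. Hence $V$ is a coset of $\Gamma_\CC$.

Each such $V$ accounts for more than $n^{g-\delta}$ components of $V_t$. So for given $t$ and $\delta$, at most $A^g$ of them occur modulo $\ZZ^g$ as $z$ varies. It remains to find $0\neq a\in\ZZ^g$ orthogonal to $\Gamma$ with $|a|\leq g!A^{g^2}$. Then $\langle a,\cdot\rangle$ is constant on $V$, and this constant determines $\langle a,z\rangle$ modulo $1$.

Let $l>g-\delta$. Consider the vectors whose first $g-\delta$ coordinates lie in $\{0,\dots,n\}$, whose $l$-th coordinate lies in $\{0,\dots,A^g\}$, and whose other coordinates vanish. There are more than $(An)^{g-\delta}$ of them, so two give the same translate of $V$. Their difference lies in $\Gamma$, and its $l$-th coordinate is non-zero and bounded by $A^g$. By Cramer's rule and the maximality of the volume, its other coordinates are bounded by $A^g$ as well. The $\delta<g$ vectors found in this way span $\Gamma_\CC$. Cramer's rule now provides $a$.
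\end{proof}

\section{Conclusion}

Fix integers $\Delta,w\geq1$ and a $\QQ$-vector space $W\subset\CC_v$ of dimension $w$. A tuple of elements of $\CC_v$ is called \emph{dependent} if it is a zero of a non-zero polynomial of degree at most $\Delta$ with coefficients in $W$. This property is unchanged by adding a rational vector to the tuple. From now on, $C$ denotes constants which depend only on $v,r,s,\Delta,w$.

\begin{prop}\label{prop_cover}
Consider a system of height at most $H$, and put $\kappa=2H\log Q$. The set $\cE$ of admissible points $y$ for which $Z(y)$ is dependent is covered by at most $\kappa^C$ periodic hyperplanes of height at most $\kappa^C$.
\end{prop}
\begin{proof}
If $v=p$, we treat the $b^g$ residue classes modulo $b$ separately. For each $y\in\cE$, choose a relation $0\neq P_y\in W[X]_{\leq\Delta}$ with $P_y(Z(y))=0$. Expand its coefficients in a basis of $W$. This gives $m:=w\binom{\Delta+\sigma}{\sigma}$ functions $\cE\to\QQ$. For $I\subset\cE$, let $U_\lambda(I)$ be the space of functions on $I$ which are rational polynomials of degree at most $\lambda$ in these $m$ functions. Its dimension is at most $(\lambda+1)^m$.

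With $J$ as in Lemma \ref{lem_rank}, put
\[
	\varepsilon=\frac{1}{5(2J)^g},\qquad N=\frac{\sigma\Delta}{\varepsilon},\qquad\lambda_0=\frac{m^2}{\varepsilon^2},
\]
and
\[
	A=4g^2NH(\lambda_0+1)^m(N+1)^\sigma.
\]
The integers $N$, $\lambda_0$ and $A$ are at most $\kappa^C$.

Let $I\subset\cE$ be non-empty, and abbreviate $U_\lambda=U_\lambda(I)$. From $\log(1+\lambda_0)<\sqrt{\lambda_0}$ we get $(1-\varepsilon)^{\lambda_0}(\lambda_0+1)^m<1$. Since $\dim U_0=1$, there is an index $1\leq\lambda\leq\lambda_0$ with
\[
	\dim U_{\lambda-1}\geq(1-\varepsilon)\dim U_\lambda.
\]
We apply the previous sections with $U=U_\lambda$. The number $\rho'$ is the rank of the evaluation map
\[
	U_\lambda\otimes\CC_v[X]_{\leq N}\to\CC_v^I,\qquad u\otimes f\mapsto\big(u(y)f(Z(y))\big)_{y\in I}.
\]
The family $P=(P_y)_{y\in I}$ is an element of $U_1\otimes\CC_v[X]_{\leq\Delta}$. Multiplication by $P$ maps $U_{\lambda-1}\otimes\CC_v[X]_{\leq N-\Delta}$ into the kernel of the evaluation map. It is injective, because every $P_y$ is non-zero. Hence
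\[
	\frac{\rho'}{\rho}\leq1-(1-\varepsilon)\prod_{t=1}^{\sigma}\Big(1-\frac{\Delta}{N+t}\Big)\leq\varepsilon+\frac{\sigma\Delta}{N}=2\varepsilon.
\]
By Lemma \ref{lem_rank}, we have $\rank\cM_n\leq\frac45\rho K^g$ for large $n$.

Let $u$ and $F$ be given by Lemma \ref{lem_minor}, and put $n'=\lfloor(n-\rho)/g\rfloor$. For large $n$ we have $n'\geq n/(2g)$, so that $\deg F\leq2g\rho NHn\leq An'$. Apply Lemma \ref{lem_hyperplanes} to $n'$, to $F(bY)$ and to the points $y/b$ with $u(y)\neq0$. A congruence $\langle a,y/b\rangle\equiv\theta$ implies $\langle a,y\rangle\equiv b\theta$ modulo $1$.

We have shown the following. Every non-empty $I\subset\cE$ carries a non-zero function $u\in U_{\lambda_0}(I)$ whose support is covered by at most $g^2A^g$ periodic hyperplanes of height at most $g!A^{g^2}$. Removing this support from $I$ lowers $\dim U_{\lambda_0}(I)$ by at least one. Starting with $I=\cE$, we reach the empty set after at most $(\lambda_0+1)^m$ steps.
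\end{proof}

\begin{thm}\label{thm_main}
Let $Z_k(x)$ be the Hurwitz zeta function $\zeta(k,x)$, its odd part $\zeta^-(k,x)$, or the $p$-adic Hurwitz zeta function on $\ZZ_p$. For all $r,\Delta,w\geq1$ and $s\geq2$ there is a constant $C$ with the following property.

For every $\QQ$-vector space $W\subset\CC_v$ of dimension $w$ and every $Q\geq3$, there is a set $\Sigma$ of at most $C(\log Q)^C$ primes such that the numbers
\[
	Z_k(x_i),\qquad2\leq k\leq s,\quad1\leq i\leq r,
\]
satisfy no non-zero polynomial of degree at most $\Delta$ with coefficients in $W$, whenever $x_1,\dots,x_r\in(0,\frac12)$ are distinct rationals whose denominators are at most $Q$ and have no prime factor in $\Sigma$.
\end{thm}
\begin{proof}
The factor $\frac12$ in our normalization of $\zeta^-$ does not affect dependence. If $v=p$, we include $p$ in $\Sigma$. For a system of height at most $H$ in $g$ variables, let $\cE^*\subset\cE$ consist of the points with $L_i(y)\not\equiv\pm L_{i'}(y)\pmod1$ for all $i\neq i'$. We prove by induction on $g$:
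\begin{quote}
There is a set $\Sigma$ of at most $\kappa^{C}$ primes such that the denominator of each $y\in\cE^*$ has a prime factor in $\Sigma$.
\end{quote}
The theorem is the case $g=r$, $L_i=Y_i$, $H=1$, with $Q^r$ in place of $Q$.

By Proposition \ref{prop_cover}, it is enough to treat the points $y\in\cE^*$ on one periodic hyperplane $\langle a,y\rangle\equiv\theta$ with $|a|\leq\kappa^C$. If $\theta\notin\ZZ$, any prime factor of the denominator of $\theta$ divides the denominators of all these points, and we put one such prime into $\Sigma$.

Suppose that $\theta\in\ZZ$, and write $a=a_0a'$ with $a'$ primitive and $a_0\geq1$. We put the prime factors of $a_0$ into $\Sigma$. The remaining points have denominator prime to $a_0$, so they satisfy $\langle a',y\rangle\in\ZZ$. For $g=1$ this means $y\in\ZZ$, which is not admissible. This starts the induction.

Let $g\geq2$. The lattice $\{z\in\ZZ^g:\langle a',z\rangle=0\}$ contains $g-1$ independent vectors with entries among $0,\pm a'_1,\dots,\pm a'_g$. So it has a basis with entries bounded by $g|a'|$. Let $B$ be the matrix whose columns form this basis. As $a'$ is primitive, each remaining point can be written as
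\[
	y\equiv By'\pmod{\ZZ^g},
\]
where $y'\in\QQ^{g-1}\cap[0,1)^{g-1}$ has the same denominator as $y$.

If there is a remaining point at all, the definition of $\cE^*$ shows that the forms $L_i\circ B$ are non-zero and distinct up to sign. So they form a system of height at most $g^2H|a'|\leq\kappa^C$ in $g-1$ variables. By \eqref{eq_difference}, the vector $Z(y)-Z(By')$ is rational. Hence $y'$ lies in the set $\cE^*$ of this new system, and the induction hypothesis supplies at most $\kappa^C$ further primes.
\end{proof}

For a single point, no condition on the prime factors of the denominator is needed.

\begin{cor}\label{cor_single}
For all but $C(\log Q)^C$ rationals $x\in(0,1)$ of denominator at most $Q$ (prime to $p$ if $v=p$), the numbers $Z_2(x),\dots,Z_s(x)$ satisfy no non-zero polynomial of degree at most $\Delta$ with coefficients in $W$.

In particular, fix $k\geq2$ and $\Delta\geq1$. For every $D\geq3$, at most $C(\log D)^C$ of the numbers
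\[
	\zeta\Big(k,\frac jD\Big),\quad\zeta^-\Big(k,\frac jD\Big)\qquad(0<j<D)
\]
are rational, or algebraic of degree at most $\Delta$.
\end{cor}
\begin{proof}
Apply Proposition \ref{prop_cover} with $g=r=H=1$. A periodic hyperplane of height $|a|$ has $|a|$ points in $[0,1)$.
\end{proof}

Finally, the twisted values are almost always independent of the untwisted ones.

\begin{cor}\label{cor_primes}
Fix $r$, $\Delta$ and an odd $s\geq3$. All but $O((\log Q)^C)$ primes $D\leq Q$ have the following property. Let $0<j_1<\dots<j_r<D/2$, and let $P$ be a rational polynomial of degree at most $\Delta$ with
\[
	P\Big(\pi,\zeta(3),\zeta(5),\dots,\zeta(s);\ \big(\zeta^-(k,j_i/D)\big)_{2\leq k\leq s,\,1\leq i\leq r}\Big)=0.
\]
Then $P(\pi,\zeta(3),\zeta(5),\dots,\zeta(s);X)$ vanishes identically in $X$.
\end{cor}
\begin{proof}
In Theorem \ref{thm_main}, take for $W$ the span of the monomials of degree at most $\Delta$ in $\pi,\zeta(3),\dots,\zeta(s)$.
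\end{proof}

\begin{rem}
The constant $C$ can be computed, and we have made no attempt to optimize it. The proof bounds the size of $\Sigma$ but does not locate its elements. The factor $\log Q$ comes from the heights of the rational points, through Lemma \ref{lem_integral} and the lower bound for $\Phi_{y,j}$. It is this factor which keeps the method from giving a finite exceptional set.
\end{rem}

\end{document}
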